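\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fB}{\mathfrak B}
\newcommand{\bq}{\mathbf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\begin{document}
\title[Endpoint Schr\"odinger maximal estimates]{Endpoint estimates for the Schr\"odinger maximal operator in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B25, Secondary 35Q41, 42B37}
\keywords{Schr\"odinger operator, maximal estimate, critical regularity}

\begin{abstract}
We prove the scale invariant maximal estimate
\[ \big\|\sup_{t\in\R}|e^{it\Delta}f|\big\|_{L^3(\R^2)}\le C\|f\|_{\dot H^{1/3}(\R^2)}. \]
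Du, Guth and Li obtained the local $H^s$--$L^3$ bound for $s>1/3$. The case $s=1/3$ was open, even locally and for data with a single dyadic frequency. As a consequence, the $H^s$--$L^q$ maximal estimates in the plane hold at the critical regularity for every $2<q<\infty$. The proof rests on an inverse theorem: near-extremal configurations concentrate on one thin slab.
\end{abstract}
\maketitle

\section{Introduction}
The solution of the free Schr\"odinger equation $i\partial_tu+\Delta u=0$ on $\R^d\times\R$ with $u(\cdot,0)=f$ is
\[ e^{it\Delta}f(x)=(2\pi)^{-d}\int e^{i(x\cdot\xi-t|\xi|^2)}\widehat f(\xi)\,d\xi. \]
Carleson's problem \cite{C} on pointwise convergence to the initial data leads to $H^s$--$L^q$ estimates for $\sup_t|e^{it\Delta}f|$. For the wave operator, such estimates are known at the critical regularity. Cho, Lee and Li \cite{CLL} proved them for all $2<q<\infty$ except the exponent at which two necessary conditions meet, and that exponent was settled in \cite{ALW,LZ}. Here we solve the same problem for $e^{it\Delta}$ when $d=2$. For waves, the sharp bound at one dyadic frequency follows from Strichartz estimates, and the task is to sum over frequencies. For the Schr\"odinger equation, the $L^3$ bound at one frequency was itself known only with an $\eps$-loss.

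\subsection{Global time-space maximal estimate}
For $d=1$ the maximal operator maps $\dot H^{1/4}$ to $L^4$ \cite{KR,KPV}. The corresponding exponent in dimension $d$ is $q=2(d+1)/d$, the limiting case of the space-time estimates conjectured by Planchon \cite{P}. For $d\ge3$ the estimate at this exponent fails \cite{DKWZ}.

For $d=2$, Bourgain \cite{B} showed that $s\ge1/3$ is necessary, and Du, Guth and Li \cite{DGL} proved the local $L^3$ bound for $s>1/3$. Scale invariant space-time estimates for $q>3$ are in \cite{LMY}. Recently OpenAI \cite{OAI} proved almost everywhere convergence in $H^{1/3}(\R^2)$ by means of a local $L^1$ estimate, deduced from a frequency localized weak $L^p$ bound for some $p>2$. The $L^3$ estimate is explicitly left open there. Our main result is the case $q=3$ of the following.

\begin{theorem}\label{global}
Let $3\le q<\infty$. Then
\[ \big\|\sup_{t\in\R}|e^{it\Delta}f|\big\|_{L^q(\R^2)}\le C_q\|f\|_{\dot H^{1-2/q}(\R^2)}. \]
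\end{theorem}

In particular, for $1\le q<\infty$ the maximal operator maps $H^s(\R^2)$ to $L^q(B(0,1))$ exactly when $s\ge\max(\frac13,1-\frac2q)$.

\subsection{Local in time estimate}
Set $s_c(q)=\max(\frac2q-\frac13,\,1-\frac2q)$. The next theorem is the counterpart of \cite[Theorem 1.1]{CLL}, with the exponent $q=3$ where the two conditions meet included.

\begin{theorem}\label{local}
Let $2<q<\infty$. The estimate
\[ \big\|\sup_{0<t<1}|e^{it\Delta}f|\big\|_{L^q(\R^2)}\le C\|f\|_{H^s(\R^2)} \]
holds if and only if $s\ge s_c(q)$.
\end{theorem}

\subsection{Estimate relative to two-dimensional measures}
For $f$ supported in a fixed ball and $z=(x,t)$, write
\[ Ef(z)=\int e^{i(x\cdot\xi-t|\xi|^2)}f(\xi)\,d\xi. \]
A measure $\mu$ on $\R^3$ is \emph{admissible} if $\mu(B(z,r))\lesssim r^2$ for all $z$ and all $r\ge1$. An example is the image of Lebesgue measure under any map $x\mapsto(x,t(x))$. We write $|\mu|$ for the total mass. Both theorems above follow from the next one.

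\begin{theorem}\label{measure}
If $\mu$ is admissible, then $\|Ef\|_{L^3(\mu)}\lesssim\|f\|_2$.
\end{theorem}

What was known, by \cite{DGL} and \cite[Theorem 1.4]{DGO}, is
\begin{equation}\label{dgl}
\|Ef\|_{L^3(B(z,\rho),\mu)}\lesssim_\eps\rho^\eps\|f\|_2,\qquad\rho\ge1.
\end{equation}
To remove the loss we describe the cases of near equality. An \emph{$R$-slab} is a box of dimensions $R\times R\times R^{1/2}$, with any orientation.

\begin{proposition}\label{inverse}
For $\eps,d>0$ there is $c>0$ such that the following holds for large $R$. Let $\|f_1\|_2,\|f_2\|_2\le1$, with supports at distance at least $d$. Let $\mu$ be admissible with $|\mu|=R^2$, and suppose $|Ef_1|,|Ef_2|\ge R^{-2/3-c}$ $\mu$-almost everywhere. Then $\mu(S)\ge R^{2-\eps}$ for some $R$-slab $S$.
\end{proposition}

On a union of few slabs we prove an estimate with no loss. It combines a weak $L^6$ bound along the slabs with the one-dimensional Strichartz estimate across them.

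\subsubsection*{Earlier work used in the proof}
Proposition \ref{inverse} uses polynomial partitioning as in \cite{G,DGL}, the Furstenberg estimate of Ren and Wang \cite{RW}, and one result from each of the recent preprints \cite{OAI,ZZ}. These are stated in Section \ref{tools}. The last two enter only through Lemma \ref{transverse}.

Section \ref{sec-line} follows the high-low method of Guth, Maldague and Wang \cite{GMW}. The ideas of charging pruned pieces to lost energy and of using a quartic potential come from \cite{OAI}. Loss-free weak $L^6$ bounds in terms of $\sum_\theta\|F_\theta\|_\infty^2$ are in \cite{Dec}; see also \cite{LY}. We need a version in terms of the local energy, and prove it in full. The splitting arguments in Section \ref{sec-proof} are in the spirit of \cite{BG,CK}.

\subsubsection*{Notation}
Lengths are rounded to powers of two. A quantity is \emph{negligible} if it decays faster than every power of the large parameter in use.

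We use wave packets of length $r$ in dimension $n=1,2$. Thus $f=\sum_Ta_T\phi_T$, where $a_T=\langle f,\phi_T\rangle$ and $\{\phi_T\}$ is a tight frame indexed by $(x_T,\xi_T)\in r^{1/2}\mathbb Z^n\times r^{-1/2}\mathbb Z^n$. Each $\phi_T$ is supported within $O(r^{-1/2})$ of $\xi_T$, and
\[ |E\phi_T(x,t)|\lesssim_M r^{-n/4}\langle r^{-1/2}(x-x_T-2t\xi_T)\rangle^{-M},\qquad|t|\lesssim r. \]
The line $x=x_T+2t\xi_T$ is the \emph{axis} of $T$. The origin of time is moved as needed.

If $f$ is supported in a disc $B(\xi_0,\theta)$ and $\mathcal L(x,t)=(\theta(x-2t\xi_0),\theta^2t)$, then $|Ef|=\theta|Eg\circ\mathcal L|$ with $g$ supported in $B(0,1)$ and $\|g\|_2=\|f\|_2$. If $\mu$ is admissible, so is $\theta^3\mathcal L_*\mu$, since the preimage of an $r$-ball is covered by $O(1/\theta)$ balls of radius $r/\theta$. We call this \emph{rescaling}. It preserves the $L^3$ norm.

\subsubsection*{Organization of the paper}
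Section \ref{sec-line} contains the estimates on the line, and Section \ref{sec-slab} the estimates on slabs. In Section \ref{sec-proof} we prove the three theorems, assuming Proposition \ref{inverse}. That proposition is proved in Section \ref{sec-inverse}.

\section{Weak $L^6$ estimates on the line}\label{sec-line}
In this section a \emph{wave} is a function $F(\cdot,t)=e^{it\partial_x^2}F_0$, where $F_0\in L^2(\R)$ has spectrum in a fixed interval. We put $\|F\|=\|F_0\|_2$. Fix an even function $k$ with $\int k=1$, $\operatorname{supp}\widehat k\subset[-1,1]$, $k\sim\langle x\rangle^{-4}$ and $|k'|\lesssim k$. For $r\ge1$ let $k_r=r^{-1}k(\cdot/r)$, and define the local energy
\[ \cE_rF=k_r*_x|F|^2. \]
The following standard facts express finite speed of propagation, local orthogonality, and the bilinear $L^2$ estimate.
\begin{enumerate}
\item[(E1)] $\cE_rF(z)\sim\cE_rF(z')$ if $|z-z'|\lesssim r$.
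\item[(E2)] If $\psi_n$ are bumps uniformly adapted to $[\frac nr,\frac{n+1}r]$, then $\sum_n\cE_r(\psi_n(D)G)\lesssim\cE_rG$ and $\cE_r(\sum_n\psi_n(D)G_n)\lesssim\sum_n\cE_rG_n$.
\item[(E3)] For packets of length $\rho\le r^2$ and $|t|\lesssim\rho$,
\[ \cE_r\Big(\sum a_TE\phi_T\Big)(x,t)\lesssim\sum|a_T|^2k_r(x-x_T-2t\xi_T). \]
The reverse inequality holds when $a_T=\langle f,\phi_T\rangle$ for all $T$.
\item[(E4)] Let $F,G$ have spectra at distance $d$, and let $\nu$ give mass at most $1$ to unit discs. Then $\int_\bq|FG|^2d\nu\lesssim_d|\bq|\inf_\bq(\cE_rF\,\cE_rG)$ for every square $\bq$ of side $r$.
\end{enumerate}

The aim of this section is the following estimate.

\begin{proposition}\label{line}
There is $c_0>0$ with the following property. Let $\ell$ be large, $\eta=10^{-3}$ and $w=\ell^{1-2\eta}$. Let $\nu$ be supported in a square of side $\ell$, with $\nu(B(z,\rho))\le\rho$ for $1\le\rho\le\ell^{1/2}$. Let $F$ be a wave with $\|F\|^2\le\ell$ and spectrum in an interval of length $\theta\ge w^{-1/2}$. Then there is a set $Z$ with $\nu(Z)\lesssim\ell^{3/2-c_0}$ such that
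\[ \nu\{z\in\bq\setminus Z:|F(z)|>\lambda\}\lesssim\theta\lambda^{-6}|\bq|\inf_\bq(\cE_wF)^3 \]
for every dyadic square $\bq$ of side $w$ and every $\lambda\ge\ell^{1/12-c_0}$.
\end{proposition}

It is proved at the end of the section. The main step is bilinear.

\begin{lemma}\label{weak2}
Let $F,G,\nu$ be as in {\rm(E4)}, with $\nu$ supported in $0\le t<r^2$. For all $\lambda,\sigma>0$,
\[ \nu\{|F|>\lambda,\ |G|>\lambda,\ \cE_rF+\cE_rG\le\sigma\}\lesssim_d\lambda^{-6}\sigma^2r^2(\|F\|^2+\|G\|^2). \]
\end{lemma}

\subsection{Pruning}
Take a real $\varphi\in C_c^\infty(-1,1)$ with $\sum_n\varphi(\cdot-n)^2=1$. At scale $2^j$ put $\varphi_n(\xi)=\varphi(2^j\xi-n)$ and $[H]_j=\sup_n\|\varphi_n(D)H\|_{L^\infty_x}$. Note that $[H]_{j-1}\lesssim[H]_j$.

Given a wave $H$ and an interval $I=[t_0,t_0+4^j)$, set
\[ g_n=\varphi_n(D)H(t_0),\qquad b_n=(1-|g_n|^{-1})_+\,g_n. \]
Let $B$ be the wave with $B(t_0)=\sum\varphi_n(D)b_n$. The \emph{pruned wave} is $H'=H-B$. Since $H'(t_0)=\sum\varphi_n(D)(g_n-b_n)$ and $|g_n-b_n|\le1$,
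\begin{equation}\label{drop}
[H']_j\lesssim1\ \text{ on }I,\qquad 2\sum_n\|b_n\|_1\le\|H\|^2-\|H'\|^2.
\end{equation}
The spectrum grows by at most $2^{1-j}$.

For $t=t_0+s\in I$ put $\xi_n=2^{-j}n$ and $\psi_n=\varphi_ne^{-is(\xi-\xi_n)^2}$. Let $g_n^t,b_n^t$ be obtained from $g_n,b_n$ by the multiplier $e^{-is(2\xi_n\xi-\xi_n^2)}$, which is a translation times a constant. Then $g_n^t=\overline{\psi_n}(D)H(t)$ and $B(t)=\sum\psi_n(D)b_n^t$. For a large constant $A$ define
\[ \beta(\cdot,t)=k_{A2^j}*\sum_n|b_n^t|. \]
Clearly $|B|\lesssim_A\beta$.

\begin{lemma}\label{energy}
If $[H]_j\le C$ on $I$ and $A$ is large in terms of $C$, then $\cE_{A2^j}H'+\beta\le\cE_{A2^j}H$ on $\R\times I$.
\end{lemma}
\begin{proof}
Fix $(x_0,t)$ and write $\beta=\beta(x_0,t)$. Take inner products and norms with the weight $\omega=k_{A2^j}(x_0-\cdot)$. For functions $V,h$ we have
\begin{equation}\label{comm}
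|\langle V,\psi_n(D)h\rangle-\langle\overline{\psi_n}(D)V,h\rangle|\lesssim A^{-1}[V]_j\int\omega|h|.
\end{equation}
Indeed, by the support of $\widehat\omega$ we may replace $V$ by $\sum_{|m-n|\le3}\varphi_m^2(D)V$, which is $O([V]_j)$. Then we use $|\omega(x)-\omega(y)|\lesssim A^{-1}\langle2^{-j}(x-y)\rangle^5\omega(x)$.

Let $B_n=\overline{\psi_n}(D)B$. Then $B=\sum\psi_n(D)B_n$, $[B]_j\lesssim1$ and $\sum\int\omega|B_n|\lesssim\beta$. By \eqref{comm}, up to errors $O(\beta/A)$,
\[ \langle H,B\rangle=\sum\langle g_n^t,b_n^t\rangle,\qquad\|B\|^2=\sum\langle B_n,b_n^t\rangle,\qquad\|B\|^2=\sum\|B_n\|^2. \]
The last two give $\|B\|^2\le\sum\|b_n^t\|^2+O(\beta/A)$. Hence
\[ \|H\|^2-\|H-B\|^2\ge\sum\int\omega\,(2|g_n^t||b_n^t|-|b_n^t|^2)-O(\beta/A)\ge2\beta-O(\beta/A).\qedhere \]
\end{proof}

Let $r=2^J$, and fix $j_0$ with $2^{-j_0}\le d/100$. Suppose $J>j_0$ and put $F_{J+1}=F$. For $j=J,\dots,j_0$, obtain $F_j$ by pruning $F_{j+1}$ at scale $2^j$ on each dyadic interval of length $4^j$ in $[0,r^2)$. Thus $F_j$ is a wave on each such interval. Let $\beta_j$ be the corresponding function $\beta$, and set
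\[ S_j=\cE_{A2^j}F_j+\sum_{i=j}^J\beta_i,\qquad h_j=(k_{A2^{j-1}}-k_{A2^j})*|F_j|^2. \]
By (E1), the values of $S_j$ on a dyadic square of side $2^j$ are comparable. Moreover, for $j<J$,
\begin{equation}\label{S}
|F-F_j|\lesssim S_j,\qquad S_J\lesssim\cE_rF,\qquad S_j\le S_{j+1}+h_{j+1}\lesssim S_{j+1}.
\end{equation}
The second bound follows from (E2) and $|b_n|\le|g_n|^2$. The third is Lemma \ref{energy}, which applies with an absolute constant $A$ by \eqref{drop}.

\subsection{A quartic functional}
We bound the total fluctuation of the local energy, uniformly in the number of scales.

\begin{lemma}\label{fluct}
$\displaystyle\int_0^{r^2}\!\!\int\sup_{j\ge j_0}\Big|\sum_{j<i\le J}h_i\Big|^2dx\,dt\lesssim r^2\|F\|^2$.
\end{lemma}
\begin{proof}
Let $\widehat{\gamma_\rho}(a)=e^{-\rho^2a^2}$ and
\[ Q_\rho(H)=\iiint H(x)\overline{H(x+y)}\,\overline{H(x+y')}H(x+y+y')\gamma_\rho(y)\gamma_\rho(y')\,dx\,dy\,dy'. \]
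In terms of $\mathcal W(a,y)=\int H(x+\frac y2)\overline{H(x-\frac y2)}e^{-iax}dx$, we have
$Q_\rho=\frac1{2\pi}\iint|\mathcal W|^2e^{-\rho^2a^2}\gamma_\rho(y)\ge0$. By the symmetry in $y$ and $y'$,
\begin{equation}\label{mono}
-\rho\,\partial_\rho Q_\rho=\frac2\pi\iint|\mathcal W(a,y)|^2\rho^2a^2e^{-\rho^2a^2}\gamma_\rho(y)\,da\,dy.
\end{equation}

Take $\rho=2^j$ and expand each of the four factors by $\sum\varphi_n^2(D)$. The term with indices $n_1,\dots,n_4$ has a kernel whose $L^1$ norm decays rapidly in $\max|n_i-n_l|$. So H\"older's inequality and \eqref{drop} give, at each time,
\[ Q_{2^j}(F_j)\lesssim\|F\|^2,\qquad|Q_{2^j}(F_{j+1})-Q_{2^j}(F_j)|\lesssim\sum_n\|b_n\|_1\le\|F_{j+1}\|^2-\|F_j\|^2, \]
the latter for $j<J$. Telescoping gives $\sum_{j_0<j\le J}(Q_{2^{j-1}}(F_j)-Q_{2^j}(F_j))\lesssim\|F\|^2$. Let $\mathcal W_j(a,y,t)$ correspond to $F_j(t)$. By \eqref{mono},
\begin{equation}\label{dissip}
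\sum_{j_0<j\le J}2^{-j}\int_{|y|\le2^{j+2}}\int_{|2^ja|\le2}|2^ja|^2|\mathcal W_j(a,y,t)|^2da\,dy\lesssim\|F\|^2.
\end{equation}

If $t,t'$ lie in one dyadic interval of length $4^j$, then $\mathcal W_j(a,0,t')=\mathcal W_j(a,2a(t-t'),t)$. Also $|\widehat{h_j}(a,t')|\lesssim|2^ja|^2|\mathcal W_j(a,0,t')|$, and $\widehat{h_j}$ is supported in $|2^ja|\le2$. Integrate in $t'$, average in $t$, and use \eqref{dissip}. This yields
\[ \int_0^{r^2}\!\!\int\sum_j|2^ja|^{-1}|\widehat{h_j}(a,t)|^2da\,dt\lesssim r^2\|F\|^2. \]

Let $P_j$ be a smooth multiplier equal to $1$ for $|2^ja|\le1$ and supported in $|2^ja|\le2$. With $h=\sum_{j_0<i\le J}h_i$ we have $\sum_{i>j}h_i=P_jh-P_j\sum_{i\le j}h_i$. By Cauchy--Schwarz, the last display bounds both $\|h\|_2^2$ and $\sum_j\|P_j\sum_{i\le j}h_i\|_2^2$. The Hardy--Littlewood maximal theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{weak2}]
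Let $C_0$ be large in terms of $d$. Multiplying $F$ and $G$ by a constant, we may assume $\sigma=P$ and $\lambda=C_0P$. Call the set in question $X$. We must show $\nu(X)\lesssim P^{-4}r^2(\|F\|^2+\|G\|^2)$. For $P\le1$ this is Chebyshev's inequality. If $P>1$ and $J\le j_0$, then $X$ is empty. In the remaining case, let $S_j$ and $h_j$ denote the sums of these functions for $F$ and for $G$.

Let $z\in X$. Then $S_J\le C_1P$ on the dyadic $r$-square containing $z$. Since $|F_{j_0}|\lesssim_d1$, \eqref{S} gives $S_{j_0}(z)\gtrsim C_0P$. So there is a largest dyadic square $\bq\ni z$, of side $2^j$ with $j_0\le j<J$, on which $S_j>2C_1P$. The distinct squares obtained in this way are disjoint. On $\bq$ we have $\sum_{i>j}h_i\ge C_1P$, so Lemma \ref{fluct} gives
\[ \sum|\bq|\lesssim P^{-2}r^2(\|F\|^2+\|G\|^2). \]
By maximality and \eqref{S}, $S_j\lesssim P$ on $\bq$. Therefore $|F_j|,|G_j|\ge P$ on $X\cap\bq$. The spectra of $F_j$ and $G_j$ are still separated, so (E4) gives $\nu(X\cap\bq)\lesssim P^{-2}|\bq|$.
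\end{proof}

\subsection{A linear estimate}
\begin{lemma}\label{weak1}
Let $\nu$ be supported in $0\le t<r^2$, with $\nu(B(z,\rho))\le\rho$ for $1\le\rho\le r$. If the spectrum of $F$ lies in an interval of length $O(\theta)$, where $\theta\ge1/r$, then
\[ \nu\{|F|>\lambda,\ \cE_rF\le\sigma\}\lesssim\theta\lambda^{-6}\sigma^2r^2\|F\|^2. \]
\end{lemma}
\begin{proof}
For a dyadic interval $\tau$ put $F_\tau=\sum_{n/r\in\tau}\varphi^2(rD-n)F$. By (E2), $\cE_rF_\tau\lesssim\cE_rF$. We may assume $F=F_{\tau_0}$ with $|\tau_0|\sim\theta$. Divide $\tau_0$ repeatedly into $K=2^{21}$ equal parts, stopping when the length is below $4K/r$.

If $|F(z)|>\lambda$, take an interval $\tau$ of the latest generation $m$ such that $|F_\tau(z)|>10^{-m}\lambda$. Either $\tau$ is terminal, or two nonadjacent children $\tau'$ satisfy $|F_{\tau'}(z)|\ge10^{-m}\lambda/2K$. In the second case rescale $\tau$ to unit length. The image of $\nu$ gives mass $O(|\tau|^{-2})$ to unit discs. Lemma \ref{weak2} at scale $r|\tau|$ bounds the measure of these points by
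\[ C\,10^{6m}|\tau|\lambda^{-6}\sigma^2r^2\sum_{n/r\in\tau}\|\varphi^2(rD-n)F\|^2. \]
For terminal $\tau$ the same bound holds, because $|F_\tau|^2\lesssim\cE_rF$ and $\int|F_\tau|^2d\nu\lesssim r\|F_\tau\|^2$. Since $K>2\cdot10^6$, we can sum over $\tau$ and $m$.
\end{proof}

\subsection{Proof of Proposition \ref{line}}
Put $r=w^{1/2}$, $\kappa=1/40$, $c_0=\eta\kappa/6$ and $\lambda_0=\ell^{1/12-c_0}$. Translate the square to $[0,\ell)^2$. We remove a harmless part of $F$, after which the local energies at scales $r$ and $w$ can be compared.

\emph{Removing heavy boxes.} Expand $F$ in packets of length $\ell$. For dyadic $\vartheta\in[\ell^{-1/2},\ell^{-2\eta}]$, partition the labels $(x_T,\xi_T)$ into boxes $U$ of size $\vartheta\ell\times\vartheta$. Call $U$ heavy if $\sum_{T\in U}|a_T|^2>\vartheta^{1+\kappa}\ell$. Assign each packet lying in a heavy box to one such box, and write $F=F'+\sum_\vartheta\sum_UF_U$.

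Fix $\vartheta$. There are $O(\vartheta^{-1-\kappa})$ heavy boxes, and each $F_U$ is negligible outside a tube of width $\vartheta^{1-\kappa}\ell$. By Chebyshev's inequality and (E1), there is a union of $\ell^{1/2}$-squares of area $O(\vartheta^\kappa\ell^2)$ outside which at most $\vartheta^{-3\kappa}$ of these tubes overlap and $\sum_U\cE_{\ell^{1/2}}F_U\le\vartheta^{-\kappa}$. This union has $\nu$-measure $O(\vartheta^\kappa\ell^{3/2})$. By Lemma \ref{weak1}, the remaining points at which some $|F_U|$ exceeds $\vartheta^{4\kappa}\lambda_0$ have measure $O(\vartheta^{1-26\kappa}\lambda_0^{-6}\ell^2)$. Put all these sets into $Z$. Then $|F-F'|\le\lambda_0/2$ outside $Z$.

\emph{Comparing the two scales.} Let $\Delta_\alpha$ be the Littlewood--Paley projection in $x$ to frequencies $|a|\sim\alpha$, where $1/w\le\alpha\lesssim1/r$. Split $F'=\sum F'_\tau$ according to frequency intervals $\tau$ of length $\vartheta=\max(\alpha,1/(\alpha\ell))$. Then $\Delta_\alpha\cE_rF'=\sum_\tau G_\tau$, where $G_\tau$ is the sum of $\Delta_\alpha k_r*(F'_\tau\overline{F'_{\tau'}})$ over $O(1)$ nearby intervals $\tau'$.

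Multiply by a Schwartz cutoff $\psi(t/\ell)$ with $\widehat\psi$ compactly supported. The space-time spectrum of $\psi G_\tau$ lies in
\[ \{(a,\omega):|a|\sim\alpha,\ |\omega+2\xi_\tau a|\lesssim\alpha\vartheta\}, \]
where $\xi_\tau\in\tau$. These sets have bounded overlap. Also $\sum_\tau\|\psi G_\tau\|_1\lesssim\ell^2$. If $\alpha\le\ell^{-1/2}$, the absence of heavy boxes and (E3) give $\|\psi G_\tau\|_\infty\lesssim\vartheta^\kappa\le\ell^{-2\eta\kappa}$. If $\alpha>\ell^{-1/2}$, then $\tau$ contains $O(\ell^\eta)$ frequencies $\xi_T$, and each packet has amplitude $O(\ell^{-\kappa/4})$. So $\|\psi G_\tau\|_\infty\lesssim\ell^{2\eta-\kappa/2}$. In both cases $\psi$ absorbs the polynomial growth in $|t|/\ell$.

The average density of $\nu$ on discs of radius $1/\alpha$ is $O(\max(\alpha,\ell^{-1/2}))$. Hence
\[ \int|\Delta_\alpha\cE_rF'|^2d\nu\lesssim\ell^{3/2}(\ell^{-2\eta\kappa}+\ell^{3\eta-\kappa/2})\lesssim\ell^{3/2-12c_0}. \]
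The part of $\cE_rF'$ with frequencies $O(1/w)$ is $O(\cE_wF')$, which is $O(\cE_wF)$ by (E3). After enlarging $Z$ we therefore have, on $\bq\setminus Z$,
\[ \cE_rF'\lesssim\sigma_\bq:=\inf_\bq\cE_wF+\ell^{-3c_0}. \]

\emph{Conclusion.} At the initial time of $\bq$, cut $F'$ off to an interval of length $Cw$. Then apply a smooth frequency cutoff at scale $\theta$ that equals $1$ on the spectrum of $F'$. The resulting wave $F''$ differs negligibly from $F'$ on $3\bq$. It satisfies $\|F''\|^2\lesssim w\sigma_\bq$, and $\cE_rF''\lesssim\sigma_\bq$ on $\bq\setminus Z$. Lemma \ref{weak1} gives
\[ \nu\{z\in\bq\setminus Z:|F|>\lambda\}\lesssim\theta\lambda^{-6}|\bq|\sigma_\bq^3,\qquad\lambda\ge\lambda_0. \]
For the squares with $\sigma_\bq\le2\ell^{-3c_0}$, add $\bq\cap\{|F|>\lambda_0\}$ to $Z$. This adds measure $O(\ell^{3/2-3c_0})$ and completes the proof. \qed

\section{Estimates on a union of slabs}\label{sec-slab}
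We first record a form of \eqref{dgl}. If $\mu$ is admissible and $\rho\ge1$, then
\begin{equation}\label{D0}
\int|Ef|^2d\mu\lesssim_\eps\Big(\rho^\eps\sup_z\mu(B(z,\rho))^{1/3}+\frac{|\mu|}\rho\Big)\|f\|_2^2.
\end{equation}
To see this, use $TT^*$ and split into cubes of side $\rho$. Adjacent cubes are handled by \eqref{dgl} and H\"older's inequality. The other pairs are handled by the bound
\begin{equation}\label{kernel}
|E(\chi^2)(z)|\lesssim\langle z\rangle^{-1},
\end{equation}
which holds uniformly for bumps $\chi$ adapted to rectangles. In particular, if $|\mu|\le R^C$, then
\begin{equation}\label{D}
\int|Ef|^2d\mu\lesssim_\eps R^\eps|\mu|^{1/3}\|f\|_2^2,\qquad\lambda^3\mu\{|Ef|\ge\lambda\}\lesssim_\eps R^\eps\|f\|_2^3.
\end{equation}

An \emph{average of range $\rho$} for $\mu$ is an operator $\cA u(z)=\int|u(z+h)|\,d\kappa_z(h)$, where each $\kappa_z$ is a measure of mass $O(1)$ on $B(0,\rho)$, and $\cA^*\mu=\iint\delta_{z+h}\,d\kappa_z(h)\,d\mu(z)$ is admissible.

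\begin{proposition}\label{slab}
There is $\eps_0>0$ with the following property. Let $\mu$ be admissible and supported in a union of $N\le R^{\eps_0}$ $R$-slabs. Let $f_1,f_2$ have norm at most $1$ and be supported in discs of radii $\theta_1,\theta_2\le d/10$ at distance at least $d$. Then, with constants depending on $d$:
\begin{enumerate}
\item[(a)] There is $e\ge0$ with $\int e\,d\mu\lesssim R^{2/3-\eps_0/2}$ and
\[ \int(|Ef_1Ef_2|-e)_+^{3/2}d\mu\lesssim(\theta_1+R^{-1/4})^{1/4}. \]
\item[(b)] If $\cA_1,\cA_2$ are averages of range $R^{1/2}$, then
\[ \int(\cA_1Ef_1\cdot\cA_2Ef_2)^{1/2}d\mu\lesssim R^{4/3}N^{5/8}. \]
\end{enumerate}
\end{proposition}

Part (a) is the loss-free estimate. Part (b) improves the factor $N^{2/3}$ given by \eqref{D}, and is used in Section \ref{sec-inverse}. We need a lemma on almost orthogonality.

\begin{lemma}\label{orth}
Let $T_j$ be finitely many bounded operators from one Hilbert space to other Hilbert spaces. Suppose $\Lambda_j>0$ and
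\[ \sup_j\sum_k\min\big(1,\|T_jT_k^*\|(\Lambda_j\Lambda_k)^{-1/2}\big)\lesssim1. \]
Then for each $f$ there are $f^j$ with $\sum\|f^j\|^2\lesssim\|f\|^2$ and $\|T_j(f-f^j)\|^2\le\Lambda_j\|f\|^2$.
\end{lemma}
\begin{proof}
Let $P_j$ be the spectral projection of $T_j^*T_j$ to $[\Lambda_j,\infty)$, and put $f^j=P_jf$. We have $P_j=A_jT_j$ with $\|A_j\|\le\Lambda_j^{-1/2}$. So $\sum_k\|P_jP_k\|\lesssim1$, and Schur's test applies.
\end{proof}

We apply this with $T_jg=E(\chi g)\in L^2(\mu_j)$, where $\chi=1$ on $\operatorname{supp}f$. We then rename $\chi f^j$ as $f^j$.

\subsection{Reduction to a frequency strip}
We begin the proof of Proposition \ref{slab}. We may assume that $R$ is large and $\theta_i\ge R^{-1/4}$. Assign each point to one slab, so that $\mu=\sum_S\mu_S$.

The reductions below are made for each $f=f_i$ separately, with $\theta=\theta_i$. For (b) they are made with $\cA_i^*\mu_S$, which is supported in $3S$, in place of $\mu_S$. We call a function an \emph{error} if its squared $L^2(\mu)$ norm is $O(R^{2/3-2\eps_0})$. Put $L=R^{100\eps_0}$.

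Let $n_S$ be the unit normal of $S$, and let $V_S$ be the set of frequencies with $|(2\xi,1)\cdot n_S|\le LR^{-1/2}$. Cover $S$ by cubes of side $R/L$. A packet of length $R$ with frequency outside $V_S$ is negligible on all but $O(R^\eps)$ of them. So \eqref{D} gives
\[ \|E(f1_{V_S^c})\|_{L^2(\mu_S)}^2\lesssim R^\eps(R/L)^{2/3}. \]
If $g$ is supported in a disc of radius $O(1/L)$, cover $S$ instead by tubes of radius $R/L$ in the corresponding direction. Each has mass $O(R^2/L)$, so $\|Eg\|^2_{L^2(\mu_S)}\lesssim R^\eps(R^2/L)^{1/3}\|g\|_2^2$.

Join two slabs if their planes make an angle at most $L^2R^{-1/2}$, and consider the connected components. If $S$ and $S'$ are not joined, then $V_S\cap V_{S'}$ has diameter $O(1/L)$. On each component we may therefore, up to an error, restrict $f$ to the frequencies that lie in some $V_S$ of that component and in no $V_{S'}$ of another. These restrictions are orthogonal.

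Fix a component. Apply a rotation and a Galilean transformation, and denote the new coordinates by $(x,y,t)$ and $(\xi,\zeta)$. Then $f$ is supported in $|\zeta|\lesssim\beta:=L^3R^{-1/2}$, and all normals are within $O(\beta)$ of the $y$-axis.

Within the component, join two slabs if their triples contain points with $|t-t'|\le R^{1.4}$ and $|y-y'|\le R^{0.95}$. Call the new components \emph{clusters}. Let $\chi$ be adapted to the $\theta\times\beta$ rectangle containing the support of $f$. Between different clusters, $|E(\chi^2)(z-z')|\lesssim R^{-1.4}$, by \eqref{kernel} or by integration by parts in $\zeta$. So Lemma \ref{orth} applies with $\Lambda_j=R^{2/3-3\eps_0}$.

Thus, up to an error, $f$ may be replaced on each cluster $\Gamma$ by a function $f_\Gamma$ supported in $\operatorname{supp}\chi$. Summed over all clusters, $\sum_\Gamma\|f_\Gamma\|_2^2\lesssim1$. The clusters do not depend on $i$.

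\subsection{Estimate on a column}
Fix a cluster and write $f=f_\Gamma$. Let $\ell=R/L^8$ and $w=\ell^{1-2\eta}$. For small $\eps_0$ we have $w\ge R^{0.99}$. After a translation, the cluster lies in $|y|\le w$, $|t|\le w^2$.

Tile space by boxes of size $\ell\times\ell^{1/2}\times\ell$ in $(x,y,t)$. The cluster meets $O(NL^{20})$ of them. On a box whose corner has last two coordinates $(y_0,t_0)$, replace $Ef$ by the wave
\[ F_{y_0,t_0}(x,t)=\iint e^{i(x\xi-t\xi^2)}e^{i(y_0\zeta-t_0\zeta^2)}f(\xi,\zeta)\,d\zeta\,d\xi. \]
By Taylor expansion, the difference is at most
\[ \sum_{(a,b)\ne(0,0)}\frac{\ell^{a/2+b}}{a!\,b!}\,|E(\zeta^{a+2b}f)|. \]
Since $\beta\ell^{1/2}=1/L$, this is an error by \eqref{D}.

By Cauchy--Schwarz, $\|F_{y_0,t_0}\|^2\le\ell^{-1/2}\|f\|_2^2$. Apply Proposition \ref{line} to $\ell^{3/4}F_{y_0,t_0}/\|f\|_2$. For $\nu$ take $c\ell^{-1/2}$ times the projection to the $(x,t)$-plane of the measure in the box. The exceptional sets have total $\mu$-measure $O(NL^{20}\ell^{2-c_0})$. If $\eps_0$ is small in terms of $c_0$, the restriction of $Ef$ to them is an error, by \eqref{D}. So is the part of $F_{y_0,t_0}$ below the height $\ell^{-2/3-c_0}\|f\|_2$. Let $U$ be what remains of $|F_{y_0,t_0}|$.

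For a dyadic $w$-square $\bq$ in the $(x,t)$-plane, let $\mu_\bq$ be the part of the measure of the cluster lying above $\bq$. Then $|\mu_\bq|\lesssim|\bq|$, because $|y|\le w$. For all $\lambda>0$ we have shown that
\[ \mu_\bq\{U>\lambda\}\lesssim\theta\lambda^{-6}|\bq|g(\bq)^3,\qquad g(\bq)^3=\ell^{1/2}\sum_{y_0}\inf_\bq(\cE_wF_{y_0,t_0})^3. \]
Here $t_0=t_0(\bq)$, and the sum is over the boxes that carry part of $\mu_\bq$. Integrating the distribution function gives
\begin{equation}\label{column}
\|U\|_{L^p(\mu_\bq)}\lesssim\theta^{1/6}|\bq|^{1/p}g(\bq)^{1/2},\qquad p=1,3.
\end{equation}

\subsection{Summing the columns}
Expand $f(\xi,\zeta)=\sum_T\phi_T(\xi)f_T(\zeta)$ in one-dimensional packets of length $w^2$. Let $v_T(y,t)=Ef_T(y,t)$ and $m_T=\|f_T\|_2^2$. Let $\omega_T(\bq)$ be the value of $k_w(x-x_T-2t\xi_T)$ at the center of $\bq$. By (E3),
\[ \cE_wF_{y_0,t_0}\lesssim\sum_T\omega_T(\bq)|v_T(y_0,t_0)|^2\quad\text{on }\bq. \]
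Define $M(\bq)=\sum_T\omega_T(\bq)m_T$ and
\[ H(\bq)=\sum_T\frac{\omega_T(\bq)}{m_T^2}\,\ell^{1/2}\sum_{y_0}|v_T(y_0,t_0)|^6,\qquad\widetilde H(\bq)=\sum_T\frac{\omega_T(\bq)}{m_T}\,\|v_T(\cdot,t_0)\|_\infty^4. \]
Let $n(\bq)$ be the number of slabs $S$ of the cluster such that $3S$ meets the column above $\bq$. Each meets $O(R^{1/2}\ell^{-1/2})$ boxes of the column. The inequalities of Minkowski and H\"older give
\begin{equation}\label{g}
g\lesssim M^{2/3}H^{1/3},\qquad g\lesssim(nR^{1/2})^{1/3}M^{1/2}\widetilde H^{1/2}.
\end{equation}

The function $v_T$ has frequencies at most $\ell^{-1/2}$ in $y$ and at most $\ell^{-1}$ in $t$. So its sums over the grid of points $(y_0,t_0)$ are bounded by the corresponding integrals. The sum of $|\bq|\omega_T(\bq)$ over the squares with a given $t_0$ is $O(\ell)$. The one-dimensional Strichartz estimates in $L^6_{t,y}$ and $L^4_tL^\infty_y$ therefore give
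\begin{equation}\label{H}
\sum_\bq|\bq|\,\big(H(\bq)+\widetilde H(\bq)\big)\lesssim\|f\|_2^2.
\end{equation}
Now restore the index $i$. The $\xi$-supports of the two functions are separated, so their packets are transversal. Hence
\begin{equation}\label{M}
\sum_\bq|\bq|M_1(\bq)M_2(\bq)\lesssim\|f_{1,\Gamma}\|_2^2\|f_{2,\Gamma}\|_2^2.
\end{equation}

By \eqref{column}--\eqref{M} and H\"older's inequality, the integral of $(U_1U_2)^{3/2}$ over the cluster is at most
\[ C\theta_1^{1/4}\sum_\bq|\bq|(M_1M_2)^{1/2}(H_1H_2)^{1/4}\lesssim\theta_1^{1/4}(\|f_{1,\Gamma}\|_2\|f_{2,\Gamma}\|_2)^{3/2}. \]
This sums over $\Gamma$. Let $e_i$ be the total error, so that $|Ef_i|\le U_i+e_i$. Then (a) holds with $e=e_1|Ef_2|+e_2|Ef_1|$, by \eqref{D}.

For (b), the terms containing an error contribute $O(R^{4/3}N^{7/12})$, by H\"older's inequality and \eqref{D}. The averages move points only to adjacent columns. So, if the cluster has $N_\Gamma$ slabs, its main term is at most
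\begin{align*}
C\sum_{\bq,\bq'}|\bq|\big(g_1(\bq)g_2(\bq')\big)^{1/4}
&\lesssim R^{1/12}\Big(\sum_\bq|\bq|n(\bq)\Big)^{5/8}(\|f_{1,\Gamma}\|_2\|f_{2,\Gamma}\|_2)^{1/2}\\
&\lesssim R^{4/3}N_\Gamma^{5/8}(\|f_{1,\Gamma}\|_2\|f_{2,\Gamma}\|_2)^{1/2}.
\end{align*}
The first sum is over squares within $O(w)$ of each other. We used the second bound in \eqref{g}, and H\"older's inequality with exponents $\frac85,8,8,8$. Summing over $\Gamma$ by Cauchy--Schwarz proves (b). \qed

\section{Proof of Theorems \ref{global}, \ref{local} and \ref{measure}}\label{sec-proof}
In proving Theorem \ref{measure} we may assume that $\mu$ is finite and, by mollification, that it has a density.

\subsection{A bilinear estimate}
\begin{proposition}\label{bil}
There is $c>0$ with the following property. If $f_1$ is supported in $B(0,\theta)$ with $\theta\le1$, $f_2$ is supported in $B(0,2)$, and the supports are at distance at least $1$, then
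\[ \|Ef_1Ef_2\|_{L^{3/2}(\mu)}\lesssim\theta^c\|f_1\|_2\|f_2\|_2. \]
\end{proposition}
\begin{proof}
By a finite decomposition, assume that both supports lie in discs of radius $1/100$. Normalize $\|f_i\|_2=1$ and write $u_i=Ef_i$. Let $2^{k_0}$ be a large constant multiple of $\theta^{-1/2}$.

Choose disjoint sets $X_{k_0},X_{k_0+1},\dots$ with $\mu(X_k)=2^k$, in decreasing order of $|u_1u_2|$, for as long as possible. Put $\lambda_k=\inf_{X_k}|u_1u_2|^{1/2}$. Since $|u_1u_2|\lesssim\theta$,
\[ \int|u_1u_2|^{3/2}d\mu\lesssim\theta+\sum_{k\ge k_0}2^k\lambda_k^3. \]
By \eqref{D}, $|u_1|,|u_2|\lesssim2^{-k/3+\eps k}$ on three quarters of $X_k$. In particular $\lambda_k\lesssim2^{-k/3+\eps k}$.

Let $\eps_1=\eps_0/10$, and let $c'>0$ be small. The indices with $\lambda_k\le2^{-k/3-c'k}$ contribute $O(\theta^{c'})$. For any other $k$, Proposition \ref{inverse} applies to every subset of measure $R^2=2^{k-2}$ of those three quarters. Remove slabs of measure at least $R^{2-\eps_1}$ one at a time. We obtain $X_k'\subset X_k$, of measure at least $2^{k-1}$, covered by $O(R^{\eps_1})$ $R$-slabs.

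Group these indices into blocks $k_j\le k<k_{j+1}$, where $k_j=(1+\eps_1)^jk_0$. Let $R_j=2^{k_j/2}$, and let $\mu_j$ be the restriction of $\mu$ to the sets $X_k'$ of the $j$th block. It is supported in at most $R_j^{\eps_0}$ $R_j$-slabs.

Let $T_jg=E(\chi g)\in L^2(\mu_j)$, with $\chi$ adapted to the disc of $f_i$. The Hilbert--Schmidt bound and \eqref{kernel} give
\[ \|T_jT_l^*\|^2\lesssim\iint\langle z-z'\rangle^{-2}d\mu_j\,d\mu_l\lesssim R_j^3\log R_l. \]
For each $j$, all but $O(1)$ indices $l$ satisfy $R_l\ge R_j^{10}$ or $R_j\ge R_l^{10}$. So Lemma \ref{orth} applies with $\Lambda_j=R_j^{1/2}$, and yields functions $f_i^j$.

Apply Proposition \ref{slab}(a) to $f_1^j,f_2^j$, and add the terms containing $E(f_i-f_i^j)$ to $e$. We get $\int e\,d\mu_j\lesssim R_j^{2/3-\eps_0/2}$. On $X_k'$ we have $\lambda_k^3\lesssim(|u_1u_2|-e)_+^{3/2}+\lambda_ke$. So the $j$th block contributes at most a constant times
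\[ (\theta+R_j^{-1/4})^{1/4}(\|f_1^j\|_2\|f_2^j\|_2)^{3/2}+R_j^{-\eps_0/4}. \]
Since $R_j\ge\theta^{-1/4}$ and $\sum_j\|f_i^j\|_2^2\lesssim1$, the sum over $j$ is bounded by a positive power of $\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{measure}}
For frequency sets $\Omega,\Omega'$, let $\fB(\Omega,\Omega')<\infty$ be the norm of $(f_1,f_2)\mapsto Ef_1Ef_2$ from $L^2(\Omega)\times L^2(\Omega')$ to $L^{3/2}(\mu)$. If $\phi$ is a real function whose level sets are null, we claim that
\begin{equation}\label{split}
\fB(\Omega,\Omega')\lesssim\sup_{a,\pm}\fB\big(\Omega\cap\{\pm(\phi-a)>0\},\ \Omega'\cap\{\pm(\phi-a)<0\}\big).
\end{equation}
Normalize $f_1,f_2$, and choose the level $a$ that halves $\int(|f_1|^2+|f_2|^2)$. This splits $Ef_i=u_i^++u_i^-$, with $\|f_1^\pm\|_2\|f_2^\pm\|_2\le1/2$. The product of $u_1^+u_2^+$ and $u_1^-u_2^-$ equals that of the two mixed terms, so
\[ |u_1u_2|\le\max_\pm|u_1^\pm u_2^\pm|+\tfrac32\big(|u_1^+u_2^-|+|u_1^-u_2^+|\big). \]
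The maximum has norm at most $2^{-1/3}\fB(\Omega,\Omega')$ and can be absorbed. This proves \eqref{split}.

Apply \eqref{split} with $\phi=\xi_1$ and then with $\phi=\xi_2$. The two supports now lie in opposite quadrants about a point $\xi_0$. Apply it again with $\phi=|\xi-\xi_0|$. By symmetry, $f_1$ is then supported in a disc $B(\xi_0,\theta)$ and $f_2$ outside it. The part of $f_2$ where $2^k\theta\le|\xi-\xi_0|<2^{k+1}\theta$ is at distance at least $2^k\theta$ from the support of $f_1$. By rescaling and Proposition \ref{bil}, it contributes $O(2^{-ck})$. Summing over $k\ge0$ shows that $\fB(\Omega,\Omega')\lesssim1$ for all $\Omega,\Omega'$. Taking $f_1=f_2$ gives the theorem. \qed

\subsection{Proof of Theorems \ref{global} and \ref{local}}
Let $s=s_c(q)$ and $p=q'<2$. Linearize the supremum by a function $t(x)$. By continuity we may take it to be a function with finitely many values plus $\eps\arctan x_1$, so that its level sets are null. After a finite angular decomposition and a rotation, it suffices to treat
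\[ T_Ng(x)=N^{-s}\int e^{i(x\cdot\xi-t(x)|\xi|^2)}\psi(\xi/N)g(\xi)\,d\xi, \]
where $N$ is dyadic and $\psi$ is a bump supported in $\{\xi_1\ge1/4,\ |\xi|\le2\}$.

Each $T_N$ is bounded from $L^2$ to $L^q$, uniformly in $N$. For $q\ge3$ this follows from Theorem \ref{measure}, the trivial $L^\infty$ bound, and scaling. For $2<q<3$ we have $N\ge1$ and $|t(x)|\le2$. Localize the packets of length $R$ to squares of side $R$. Theorem \ref{measure} and H\"older's inequality then give
\[ \big\|\sup_{|t|\lesssim R}|Ef|\big\|_{L^q(\R^2)}\lesssim R^{2/q-2/3}\|f\|_2. \]
We use this with $R=N^2$, and with $R=1$ for the low frequencies.

It remains to show that the form $B(v,v')=\sum_N\langle T_N^*v,T_N^*v'\rangle$, summed over any finite set of $N$, is bounded on $L^p\times L^p$. Let $\fB<\infty$ be its norm. The kernel of $T_NT_N^*$ is $O(N^{2-2s}\langle N(x-x')\rangle^{-10})$ unless
\begin{equation}\label{slope}
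|x_1-x_1'|\sim N|t(x)-t(x')|.
\end{equation}
The sum over $N$ of these majorants is bounded from $L^p$ to $L^q$, by the Hardy--Littlewood--Sobolev inequality.

The inequality \eqref{split} also holds for the norm of $B$ on $L^p(\Omega)\times L^p(\Omega')$. Indeed, if the level $a$ halves $\int(|v|^p+|v'|^p)$, the two diagonal terms carry the total factor $2^{1-2/p}<1$. Apply it with $\phi=t(x)$ and with $\phi=x_1$, obtaining levels $t_0$ and $a$. Put $\tau(x)=|t(x)-t_0|$ and $\sigma(x)=|x_1-a|$, and apply it with $\phi=\tau$ and with $\phi=\sigma$.

For $x\in\Omega$ and $x'\in\Omega'$, condition \eqref{slope} now reads $\sigma(x)+\sigma(x')\sim N(\tau(x)+\tau(x'))$. By symmetry we may assume that $\tau(x)>\tau(x')$ always. Let $\|v\|_p=\|v'\|_p=1$. There are two cases.

\emph{Case 1: $\sigma(x)>\sigma(x')$ always.} Let $v_N$ be the part of $v$ where $\sigma/\tau\sim N$. Then
\[ |B(v,v')|\le C+\sum_N\|T_N^*v_N\|_2\|T_N^*v'\|_2\lesssim1+\fB^{1/2}. \]

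\emph{Case 2: $\sigma(x)<\sigma(x')$ always.} Let $v_k$ be the part of $v$ where $2^k\le\tau<2^{k+1}$, and $v_l'$ the part of $v'$ where $2^l\le\sigma<2^{l+1}$. Then
\[ |B(v,v')|\le C+\sum_{k,l}\sum_{N\sim2^{l-k}}\|T_N^*v_k\|_2\|T_N^*v'_l\|_2. \]
By Cauchy--Schwarz, the sum over any product set of indices $\mathcal K\times\mathcal K'$ is at most
\[ C\fB\Big(\sum_{\mathcal K}\|v_k\|_p^2\Big)^{1/2}\Big(\sum_{\mathcal K'}\|v_l'\|_p^2\Big)^{1/2}. \]
So the terms with $\|v_k\|_p^p\le1/J$ or $\|v_l'\|_p^p\le1/J$ contribute $O(J^{1/2-1/p}\fB)$. There remain $O(J^2)$ terms, each of size $O(1)$.

Altogether $\fB\lesssim J^2+\fB^{1/2}+J^{1/2-1/p}\fB$. Taking $J$ large gives $\fB\lesssim1$.

Finally, $s\ge1-2/q$ is necessary in Theorem \ref{local} by Sobolev embedding at $t=0$. At unit frequency, Bourgain's example \cite{B} gives $\|\sup_{0<t<R}|Ef|\|_{L^1(B(0,R))}\ge R^{4/3-\eps}\|f\|_2$ for arbitrarily large $R$. H\"older's inequality and scaling to frequency $R^{1/2}$ yield $s\ge2/q-1/3$. \qed

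\section{Proof of Proposition \ref{inverse}}\label{sec-inverse}
We argue along sequences of counterexamples with $R\to\infty$, and pass to subsequences freely. We write $X\la Y$ for $X\le R^{o(1)}Y$, and $X\approx Y$ if also $Y\la X$. Once such a relation is known, an auxiliary number $L\approx1$ can be chosen larger than any given power of the implicit factors. Negligible errors are omitted.

We use a parameter $W=R^\delta$, where $\delta\to0$ so slowly that Schwartz tails beyond $W^{1/2}$ are negligible. We also use the usual uniformization. A set of unit cubes in a ball of radius $R^C$ has a subset of proportion $\approx1$ in which every occupied dyadic $R^b$-cube contains $R^{h(b)+o(1)}$ elements, uniformly in $b$. Here $h$ is a nondecreasing Lipschitz function.

\subsection{Known estimates}\label{tools}
Call $g_1,g_2,g_3$ \emph{$\nu$-transverse} if the unit vectors along $(2\xi_i,1)$ have determinant at least $\nu$ in absolute value, for all $\xi_i\in\operatorname{supp}g_i$.

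\smallskip\noindent{\bf(K1)} \emph{Trilinear restriction} (\cite{BCT}; see \cite[\S3.1]{OAI} for the dependence on $\nu$). For $\nu$-transverse functions,
$\int_{B(z,r)}\prod|Eg_i|\le C_\eps\nu^{-C_\eps}r^\eps\prod\|g_i\|_2$.

\smallskip\noindent{\bf(K2)} \cite[Theorem 1.4]{ZZ}. Let $1\le\alpha\le2$. If $\mu$ is supported in a ball of radius $r$ and $\mu(B(z,\rho))\le\rho^\alpha$ for $\rho\ge1$, then
$\int|Eg|^2d\mu\lesssim_\eps r^{2(\alpha-1)/3+\eps}\|g\|_2^2$.

\smallskip\noindent{\bf(K3)} \cite[Proposition 3.1]{OAI}. There is $c>0$ such that the following configuration does not exist for large $r$. The set $X$ consists of at least $r^{2-c}$ lattice unit cubes in a ball of radius $r$, and at most $r^c\rho^2$ of them meet any ball of radius $\rho\ge1$. The functions $g_i$ are $r^{-c}$-transverse, have norm at most $1$, and satisfy $\sup_Q|Eg_i|\ge r^{-2/3-c}$ for all $Q\in X$.

\smallskip\noindent{\bf(K4)} \cite[Theorem 4.1]{RW}. For $s\in(0,1]$, $t\in(0,2]$ and $\eps>0$, there is $\eta>0$ such that the following holds for small $\varrho$. Let $P$ be a $(\varrho,t,\varrho^{-\eta})$-set of $\varrho$-squares in $[0,1]^2$. Suppose that each square meets a $(\varrho,s,\varrho^{-\eta})$-set of about $M$ $\varrho$-tubes. Then the total number of tubes is $\gtrsim M\varrho^{-\min(t,(s+t)/2,1)+\eps}$. Here a $(\varrho,t,C)$-set has proportion at most $Cr^t$ in each ball of radius $r\ge\varrho$.

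\smallskip\noindent{\bf(K5)} \cite[Corollary 1.7, Lemma 5.7]{G}. For a finite measure on $\R^3$ with a density and $D\ge1$, there is a product of nonsingular polynomials, of degree at most $D$, whose zero set $Z$ divides $\R^3$ into $\sim D^3$ cells of comparable measure. A line enters at most $D+1$ cells. In a cylinder of radius $\rho$, the nonsingular points of $Z$ whose tangent plane makes an angle larger than $a$ with the axis lie in $O_D(1)$ segments of length $\rho/a$.

\smallskip\noindent{\bf(K6)} \emph{Decoupling for the parabola} \cite{BD}, in its cylindrical form. Let the $g_\tau$ be supported in distinct lattice squares of side $1/K$, or in bounded dilates of them, within $O(1/K)$ of a line. Then, for a cube $Q$ of side $K^2$,
$\|\sum Eg_\tau\|_{L^6(Q)}^2\lesssim_\eps K^\eps\sum\|Eg_\tau\|^2_{L^6(w_Q)}$, where $w_Q$ decays rapidly off $Q$.

\subsection{Transverse triples}
We first extend (K3) to measures of arbitrary shape.

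\begin{lemma}\label{transverse}
There is $c_1>0$ such that the following is impossible for large $R$: $\mu$ is admissible, $|\mu|\ge R^{2-c_1}$, the functions $g_1,g_2,g_3$ are $R^{-c_1}$-transverse with norm at most $1$, and
\[ \sup_{B(z,R^{c_1})}|Eg_i|\ge R^{-2/3-c_1}\qquad\text{for $\mu$-almost every $z$ and each $i$.} \]
\end{lemma}
\begin{proof}
Take counterexamples with $c_1\to0$ and $|\mu|\approx R^2$. Move each point to a nearby point where $|Eg_1|$ is large, and apply \eqref{D0}. This shows that a ball of radius $R^2$ carries mass $\approx R^2$.

Pigeonhole the masses of the unit cubes and the displacements to the three suprema, and translate the $Eg_i$. We obtain a set $X$ of unit cubes of comparable masses, with total mass $\approx R^2$, such that $\sup_Q|Eg_i|\ga R^{-2/3}$ for $Q\in X$.

Let $\psi_r=r^{-3}\langle\cdot/r\rangle^{-10}$. For a dyadic $r$-cube $B$ with center $z_B$, put $m_i(B)=r^2(|Eg_i|^2*\psi_r)(z_B)$. By randomization, (K1) holds for functions with values in Hilbert spaces. Apply it to $z\mapsto Eg_i(z+\cdot)\in L^2(\psi_r)$. For $1\le r\le R^2$ this gives
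\begin{equation}\label{tri}
\sum_B\prod_{i=1}^3m_i(B)^{1/2}\la1,
\end{equation}
the sum being over the cubes that meet our ball.

The case $r=1$ gives $\#X\la R^2$. So the cubes of $X$ have mass $\approx1$, and $X$ has $\la\rho^2$ cubes in each ball of radius $\rho$. Uniformize $X$. Then $h(b)\le2b$ and $h(2)=2$, so $\alpha:=\sup_{0<b\le2}h(b)/b$ lies in $[1,2]$.

Fix $b>0$ and let $r=R^b$. By \eqref{tri}, some occupied $r$-cube $B$ satisfies $\prod m_i(B)^{1/2}\la R^{h(b)-2}$. On $B$ we have $Eg_i=Eg_{i,B}$, with $\|g_{i,B}\|_2^2\lesssim m_i(B)$ and supports enlarged by $O(r^{-1/2})$. To obtain $g_{i,B}$, cut $Eg_i$ off to a disc of radius $Cr$ at a suitable time, and apply a smooth frequency cutoff.

By \eqref{D}, $\|g_{i,B}\|_2^3\ga R^{h(b)-2}$ for each $i$. Comparing with the product, $\|g_{i,B}\|_2^3\approx R^{h(b)-2}$. After normalization, the three functions therefore have suprema $\ga R^{-h(b)/3}$ on each of the $\approx R^{h(b)}$ cubes of $X$ in $B$.

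Now (K2) gives $h(b)/3\le2(\alpha-1)b/3$. Taking the supremum over $b$ yields $\alpha\le2\alpha-2$, so $\alpha=2$. Choosing $b$ with $h(b)/b$ close to $2$ contradicts (K3).
\end{proof}

\subsection{An incidence lemma}
The next lemma describes near equality in the bilinear Kakeya inequality when each point has many coplanar directions.

\begin{lemma}\label{incidence}
Fix $s\in(0,1]$, and let $R^c\le\Delta\le R^C$. Let $\cQ$ be a set of $N$ lattice unit cubes in a ball of radius $\Delta$. Let $\T$ be a set of lines with directions $(2\xi_T,1)$, where $\xi_T=O(1)$. Suppose that for each $Q\in\cQ$ there is a set $\T(Q)\subset\T$ of $\approx M$ lines, passing within $\la1$ of $Q$, such that:
\begin{enumerate}
\item[(i)] their frequencies $\xi_T$ lie within $\la1/\Delta$ of a line;
\item[(ii)] any disc of radius $\theta\in[1/\Delta,1]$ contains $\la\theta^sM$ of these frequencies, counted with multiplicity.
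\end{enumerate}
If $\#\T\la MN^{1/2}$, then $\ga N$ of the cubes meet one box of dimensions $N^{1/2}\times N^{1/2}\times1$.
\end{lemma}
\begin{proof}
\emph{Two planar bounds.} Let $\varrho$ be a fixed negative power of $\Delta$. Consider a bipartite graph between $n$ $\varrho$-squares in $[0,1]^2$ and a multiset of lines, in which neighbors are within $\la\varrho$ of each other. Suppose that there are $\ga nM'$ edges. Suppose also that each square has $\la\theta^sM'$ neighbors with slope in any interval of length $\theta\ge\varrho$.

Then there are $\ga M'n^{1/2}$ lines. Indeed, $\ga n$ squares have $\ga M'^2$ pairs of neighbors at an angle $\ga1$, and each such pair occurs for $\la1$ squares.

Suppose in addition that the squares form a $(\varrho,t,\varrho^{-\eta})$-set with $n\le\varrho^{-t-\eta}$, where $0<t<2$ and $\eta$ is small in terms of $s$ and $t$. Then there are at least $M'n^{1/2}\varrho^{-\gamma}$ lines, for some $\gamma>0$. To see this, pigeonhole so that, at $\ga n$ squares, the neighbors fill $\approx M'/v$ $\varrho$-tubes with about $v$ lines each. We may also arrange that the tubes meet a fixed translate of the square. Then apply (K4), noting that $\min(t,\frac{s+t}2,1)>\frac t2$.

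If every line with an edge has degree about $w$, these bounds give $w\la n^{1/2}$ and $w\la n^{1/2}\varrho^\gamma$, respectively.

\emph{The time interval.} By (i) and pigeonholing, we may assume that (ii) holds for the first coordinates of the $\xi_T$. Project to the $(x_1,t)$-plane. Pass to a subset of $\cQ$ whose projection $P$ is uniform, and has about $n_0$ cubes above each square. Occupied $\Delta^b$-squares contain $\approx\Delta^{h(b)}$ elements of $P$, where $0\le h'\le2$. Join $p\in P$ to the lines of $\T(Q)$ for the cubes $Q$ above $p$. Each edge arises from $\la1$ cubes, so there are $\approx NM$ edges.

We claim that $h(b)=\min(2b,h(1))$. If not, there is $t\in(0,2)$ such that, for every $\eta>0$, some interval $[b_1,b_2]\subset[0,1]$ satisfies
\begin{gather*}
h(b_2)-h(b)\ge t(b_2-b)-\tfrac\eta2(b_2-b_1)\quad\text{for }b_1\le b\le b_2,\\
h(b_2)-h(b_1)\le(t+\tfrac\eta2)(b_2-b_1).
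\end{gather*}
If $h$ is not concave, take a maximal interval on which it lies below its least concave majorant. If it is concave, take a short interval ending at a point where $0<h'<2$.

Pigeonhole the edges, from small scales to large. We may then assume that, whenever these numbers are nonzero, each line has about $w_1$ neighbors in a $\Delta^{b_1}$-square, has neighbors in about $w_2$ such squares within a $\Delta^{b_2}$-square, and has neighbors in about $w_3$ of the larger squares. Thus
\[ w_1w_2w_3\ga NM/\#\T\ga N^{1/2}\ga\Delta^{h(1)/2}. \]
Apply the planar bounds in each of the three ranges of scales, inside a square that has at least the average number of edges. The three values of $M'$ are $n_0M$, $n_0M\Delta^{h(b_1)}/w_1$ and $n_0M\Delta^{h(b_2)}/(w_1w_2)$. The second bound applies in the middle range. We get $w_1w_2w_3\la\Delta^{h(1)/2-\gamma(b_2-b_1)}$, a contradiction.

By the claim, $\ga N$ cubes lie in a time interval $I$ of length $N^{1/2}$.

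\emph{The plane.} Keep only these cubes, and join each $Q$ to $\T(Q)$. Delete vertices of small degree one at a time. We may then assume that each cube has $\ga M$ lines and each line has $\ga N^{1/2}$ cubes. There is nothing to prove if $N\approx1$.

Fix a cube $Q_0$. By (i), its lines stay within $\la1$ of a plane $\Pi$. Each such line $T_0$ has $\ga N^{1/2}$ cubes at distance $\ga N^{1/2}$ from $Q_0$. By (ii), it is crossed there by $\ga MN^{1/2}\ga\#\T$ distinct lines at an angle $\ga1$.

Consequently $\ga MN^{1/2}$ lines $T$ cross $\ga M$ of the lines $T_0$ in this way. By (ii), two of the lines crossed by $T$ make an angle $\ga1$. So $T$ contains two points near $\Pi$ that are $\ga N^{1/2}$ apart. During $I$, it therefore stays within $\la1$ of $\Pi$ and within $\la N^{1/2}$ of $Q_0$. These lines have $\ga MN$ edges, and hence $\ga N$ cubes.
\end{proof}

\subsection{Flat configurations}
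Let $R^c\le r\le R^C$. For a set $\T$ of packets of length $r$ and a lattice $r^{1/2}$-cube $Q$, let $\T(Q)$ consist of the packets whose axes pass within $10Wr^{1/2}$ of $Q$. Let $Q^*$ be the $2Wr^{1/2}$-neighborhood of $Q$. A set of packets is \emph{flat} if its frequencies lie within $\la r^{-1/2}$ of a line. The following is a form of the refined decoupling of \cite{GIOW,DORZ}.

\begin{lemma}\label{refined}
Let $\cQ$ be a set of $r^{1/2}$-cubes in $B(0,2r)$ for which $\T(Q)$ is flat, and let $|a_T|\le a$. For each $Q$ choose some dyadic squares of side $r^{-1/4}$, and let $\T'(Q)$ consist of the packets of $\T(Q)$ with frequencies in them. If $\#\T'(Q)\le M$ for all $Q$, then
\[ \sum_{Q\in\cQ}\int_{Q^*}\Big|\sum_{\T'(Q)}a_TE\phi_T\Big|^6\la M^2a^6r^{-1}\#\T. \]
\end{lemma}
\begin{proof}
Let $\kappa=R^\eps$ and $\theta_j=r^{-1/4}\kappa^{-j}$. Let $J$ be the last index with $\theta_J\ge\kappa^2r^{-1/2}$. For a square $\tau$ of side $\theta_j$, put $v_\tau=\sum_{\xi_T\in\tau}a_TE\phi_T$. Let $n_\tau(z)$ count the packets with $\xi_T\in\tau$ and $|x-x_T-2t\xi_T|\le(4-j/J)Wr^{1/2}$. Let $Y_\tau$ be the set of $z$ with $|t|\le(j+3)r$ at which these packets form a nonempty flat set. Define
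\[ I_j=\sum_\tau\int_{Y_\tau}|v_\tau|^6n_\tau^{-2}. \]

Tile space by the boxes $\Box$ that become $\kappa^2$-cubes when $\tau$ is rescaled. If $\Box$ meets $Y_\tau$, choose $z\in\Box\cap Y_\tau$ minimizing $n_\tau$. Any packet counted for a child $\tau'$ at a point of $W^{1/2}\Box$ is also counted for $\tau$ at $z$. Children with no such packet are negligible, and the others lie near a line. By (K6) and H\"older's inequality,
\[ \int_\Box|v_\tau|^6\la n_\tau(z)^2\sum_{\tau'}\int_{W^{1/2}\Box\cap Y_{\tau'}}|v_{\tau'}|^6n_{\tau'}^{-2}. \]
Thus $I_j\la I_{j+1}$. The same argument on the $r^{1/2}$-cubes covering $Q^*$, applied to the chosen squares, bounds the left side in the lemma by $\la M^2I_0$. Finally $I_J\lesssim\kappa^C\sum\|a_TE\phi_T\|_6^6\lesssim\kappa^Ca^6r^{-1}\#\T$, and $\eps$ is arbitrary.
\end{proof}

Say that $g$ is \emph{flat at scale $r$} along $\mu$ if, for $\mu$-almost every $z$, the function $Eg$ agrees on $B(z,30Wr^{1/2})$ with some $Eg_z$, up to a negligible error. Here $\|g_z\|_2\lesssim1$, and $g_z$ is supported within $\la r^{-1/2}$ of a line. This property persists when $r$ is decreased.

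\begin{lemma}\label{flat}
Let $\mu$ be admissible and supported in a ball of radius $r$, with $|\mu|=\rho^2\ge R^{-C}$. Let $g_1,g_2$ have norm at most $1$ and supports at distance $\ga1$, and be flat at scale $r$. Suppose $\cA_iEg_i\ga\rho^{-2/3}$ $\mu$-almost everywhere, for averages $\cA_i$ of range $Wr^{1/2}$. Then $\rho\ga r^{1/2}$, and some box of dimensions $\rho\times\rho\times r^{1/2}$ has measure $\approx\rho^2$.
\end{lemma}
\begin{proof}
Expand $g_i$ in packets of length $r$. Discard those that are far from the ball or have coefficients below $R^{-C'}$, with $C'$ large. The coefficient $a_T$ is a constant times $\langle Eg_i(\cdot,t),E\phi_T(\cdot,t)\rangle$, for any $t$. So the remaining sets $\T_i(Q)$ are flat whenever $\mu(Q)>0$.

By pigeonholing, we may assume that $|a_T|\sim a_i$ on $\T_i$, so that $a_i^2\#\T_i\lesssim1$. We may also assume that $\mu$ is carried by $N$ cubes $Q$ with $\mu(Q)\approx\rho^2/N$ and $\#\T_i(Q)\sim M_i$. Admissibility gives $\rho^2\la Nr$.

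Suppose that $v$ has frequencies in a square of side $\theta\ge r^{-1/4}$. An admissible measure has average density $O(\theta)$ on balls of radius $1/\theta$, so
\begin{equation}\label{gain}
\int_Q(\cA_iv)^6d\mu\lesssim\theta\int_{Q^*}|v|^6.
\end{equation}
With $\theta\sim1$, Lemma \ref{refined} yields
\begin{equation}\label{sharp}
(Nr)^{-1}\la\rho^{-2}\la M_i^2a_i^6r^{-1}\#\T_i\lesssim r^{-1}(M_i/\#\T_i)^2.
\end{equation}
On the other hand, two transversal packets share $\la1$ cubes, so $NM_1M_2\la\#\T_1\#\T_2$. Hence all terms of \eqref{sharp} are $\approx$ equal. In particular $\rho^2\approx Nr$ and $\#\T_1\approx M_1N^{1/2}$.

Call a dyadic square of side $\theta\ge r^{-1/4}$ heavy at $Q$ if it contains the frequencies of at least $L\theta^{1/12}M_1$ packets of $\T_1(Q)$. This forces $\theta^{1/12}\lesssim1/L$, and there are $O(\theta^{-1/12})$ heavy squares of side $\theta$. List the maximal heavy squares of each size at each $Q$. Apply \eqref{gain} and Lemma \ref{refined} to one square from each list at a time. By the triangle inequality and \eqref{sharp}, the heavy squares contribute
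\[ \la\sum_{\theta^{1/12}\lesssim1/L}\theta^{-1/12}\theta^{1/6}\rho^{-1/3}\lesssim L^{-1}\rho^{-1/3} \]
to the $L^6(\mu)$ norm of $\cA_1Eg_1$.

Let $\T'(Q)$ be the set of the other packets of $\T_1(Q)$. On the cubes with $\#\T'(Q)\le M_1/L$, they contribute $\la L^{-1/3}\rho^{-1/3}$, by Lemma \ref{refined}. But the norm of $\cA_1Eg_1$ on any half of the cubes is $\ga\rho^{-1/3}$. For a suitable $L\approx1$, half of the cubes therefore have $\#\T'(Q)\ge M_1/L$. Apply Lemma \ref{incidence} to these, with $\Delta=r^{1/2}$ and $s=1/24$.
\end{proof}

\subsection{Proof of Proposition \ref{inverse}}
Suppose $|\mu|=R^2$ and $|Ef_1|,|Ef_2|\ga R^{-2/3}$ along a sequence. It suffices to find an $R$-slab of measure $\approx R^2$ along a subsequence. Mollifying at scale $R^{-10}$, we may assume that $\mu$ has a density.

Choose $A,D,K_0\to\infty$ with $\log A=o(\log K_0)$, and let $\delta=3/\log_2A$. Let them grow so slowly that all constants below that depend only on them are at most $\log R$.

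\subsubsection*{Step 1. Reduction to many directions}
For each $z$, take the largest $m$ such that some lattice square $\tau$ of side $\theta=K_0^{-m}$ satisfies $|E(f_11_\tau)(z)|\ge c(20A)^{-m}|Ef_1(z)|$. Since $|E(f_11_\tau)|\le\theta$, we have $\theta\ge1/R$ and $(20A)^m\approx1$. By maximality, at least $10A$ children of $\tau$ contribute at least $|E(f_11_\tau)(z)|/2K_0^2$ each. Choose $A$ of them that are pairwise nonadjacent.

Pigeonhole $m$ and the relative positions of these children. Let $X_\tau$ be the set of points that choose $\tau$. By \eqref{D}, $(R^{-2}\mu(X_\tau))^{2/3}\la\|f_11_\tau\|_2^2$. Since $\sum\mu(X_\tau)\approx R^2$, one set $X_\tau$ has measure $\approx R^2$.

Rescale this $\tau$. We get an admissible measure of mass $R'^2\approx\theta^3R^2\ga1$. We also get $A$ functions, with $1/K_0$-separated supports and $\sum\|\cdot\|_2^2\le1$, whose extensions are $\ga R'^{-2/3}$ almost everywhere. We claim that
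\begin{equation}\label{claim}
\text{the rescaled measure gives mass $\approx R'^2$ to an $R'$-slab.}
\end{equation}

Assume this. Then $\mu$ gives mass $\approx R^2$ to a tube of radius $R'/\theta$ and length $R'/\theta^2$, in the direction of $\tau$. Suppose $\theta\le R^{-\eps}$ for a fixed $\eps>0$. Cover the tube by balls of radius $R'/\theta$. Each packet of $f_2$ of length $R'/\theta^2$ is transversal to the tube, so it meets $\la1$ balls. By \eqref{D}, $R^{2/3}\la(R'/\theta)^{2/3}\approx(\theta R^2)^{1/3}$, which is false. So $\theta\approx1$, and \eqref{claim} gives the required $R$-slab.

If $R'\approx1$, then \eqref{claim} follows from \eqref{D0} with a suitable $\rho\approx1$. Otherwise $R'\ge R^c$. From now on we write $R$, $\mu$ and $f_1,\dots,f_A$ for the rescaled objects. Thus $|Ef_i|\ge\lambda\approx R^{-2/3}$. By \eqref{D0}, we may assume that $\mu$ is supported in a ball of radius $R^2$.

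\subsubsection*{Step 2. Flatness at a small scale}
Let $K=R^{c_1/100}$, and tile space by cubes $B$ of side $K^2$. Call a square $\tau$ of side $1/K$ significant for $(B,i)$ if $\sup_{2B}|E(f_i1_\tau)|\ge K^{-3}\lambda$.

If the significant squares do not lie within $O(1/K)$ of a line, three of them are $cK^{-2}$-transverse. By Lemma \ref{transverse}, the cubes where this happens have total measure $O(AK^6R^{2-c_1})$. Discard them.

For each other $B$ and each $i$, let $\chi_{B,i}$ be a smooth cutoff, in the normal variable, to a strip of width $O(1/K)$ containing the significant squares. Put $E_ig=E(\chi_{B,i}g)$ on $B$. Then $|E_if_i|\ge\lambda/2$ almost everywhere. Also $|E_ig|\le\cA_iEg$, where $\cA_i$ is an average of range $KW$ given by the kernel of $\chi_{B,i}$. The measure $\cA_i^*\mu$ is admissible because this kernel is the same throughout $B$.

\subsubsection*{Step 3. Polynomial partitioning}
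We build a tree. A node $O$ consists of a restriction $\mu_O$ of $\mu$, supported in a ball of radius $r$, an index set $I$, and functions $f_{O,i}$, $i\in I$. They satisfy $|E_if_{O,i}|\ge\lambda_O$ $\mu_O$-almost everywhere. Put $m_O=\sum_{i\in I}\|f_{O,i}\|_2^2$. At the root, $r=R^2$ and $\#I=A$.

If $r\le K^2W$, the node is a leaf. Otherwise, expand in packets of length $r$ and apply (K5) to $\mu_O$. The \emph{wall} is the $3Wr^{1/2}$-neighborhood of $Z$.

Suppose that half of the mass lies off the wall. To each cell, with the wall removed, assign the packets whose axes enter the cell. These cells are the children $O'$, and $\sum m_{O'}\lesssim Dm_O$. Discard those with $m_{O'}>CD^{-2}m_O$. For a large absolute constant $C$, a quarter of the mass remains, and $\sum m_{O'}^{3/2}\lesssim m_O^{3/2}$. The lower bound $\lambda_O$ changes negligibly, and $r,I$ are unchanged.

Suppose instead that half of the mass lies in the wall. Cover the wall by cubes $B'$ of side $r/W$, and give each packet the cylinder of radius $100Wr^{1/2}$ about its axis. A packet is transversal for $B'$ if its cylinder contains a nonsingular point of $Z\cap2B'$ where the angle with the tangent plane exceeds $W^2r^{-1/2}$. Otherwise it is tangential. By (K5), a packet is transversal for $O_D(1)$ cubes. The sum of the tangential packets is flat at scale $r$ along the part of the wall in $B'$.

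At each point and for each $i$, one of the two sums contributes at least $\lambda_O/3$. So there are a type and a set $I'\subset I$ with $\#I'\ge\#I/2$ that work on a part of mass at least $2^{-A-2}|\mu_O|$. The children are the pieces of this part in the cubes $B'$, with the sums of that type. In the transversal case, $r$ becomes $O(r/W)$ and $\sum m_{O'}\le C_Dm_O$. In the tangential case, $\sum m_{O'}\lesssim W^3m_O$, and we keep $r$ and declare the children to be leaves.

A branch has at most $2/\delta$ wall steps, so $\#I\ge2$ throughout. Each cellular step divides $m_O$ by at least $D$, while $m_O\gtrsim\lambda_O^2$. So a branch has $O(\log R/\log D)$ cellular steps, and their constant losses multiply to $R^{o(1)}$. The frequency supports grow by $O(K^{-1}\log R)$, and so stay separated. We conclude that
\begin{equation}\label{tree}
\lambda_O\approx\lambda,\qquad\sum_{\text{leaves}}|\mu_O|\approx R^2,\qquad\sum_{\text{all nodes}}m_O^{3/2}\la1.
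\end{equation}
By \eqref{D} for $\cA_i^*\mu_O$, every node also satisfies $|\mu_O|\la R^2m_O^{3/2}$.

Remove each node whose $m_O$ is less than $1/L$ times that of its parent, together with its descendants. Remove also the leaves with $|\mu_O|\le R^2m_O^{3/2}/L$. Each node has $\la1$ children, so the mass removed is $\la R^2/L$. Choose $L\approx1$ suitably and pigeonhole. We retain $\approx R^2/\rho^2$ leaves, each with
\begin{equation}\label{leaf}
|\mu_O|\approx\rho^2\approx R^2m_O^{3/2}.
\end{equation}

\subsubsection*{Step 4. Each leaf is a slab}
Fix a retained leaf. Divide two of its functions by $m_O^{1/2}$, and call them $g_1,g_2$. By \eqref{leaf}, $|E_ig_i|\ga\rho^{-2/3}$.

If the leaf is tangential, Lemma \ref{flat} applies with its radius $r\ge K^2$. If $r\le K^2W$, restrict to one cube $B$ and replace $g_i$ by $\chi_{B,i}g_i$. Then the lemma applies with $r=K^2$ and no averaging. In either case $\rho\ga K$, and a ball of radius $\rho$ has mass $\approx\rho^2$.

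We claim that $\rho\ga K^2$. If not, restrict this ball to one cube $B$, on which $E_1g_1=Eg$ with $g$ supported in a strip of width $O(1/K)$. Choose coordinates in which the strip is $|\zeta|\lesssim1/K$. Cut the ball into layers of thickness $\rho^{1/2}$ in $y$. On the $j$th layer $Eg=Eg^j$, where $g^j$ is obtained by localizing the data to a $y$-interval of length $W\rho^{1/2}$. Then $\sum\|g^j\|_2^2\la1$, and $\|g^j\|_2^2\la\rho^{1/2}/K$ by Bernstein's inequality. But \eqref{D} gives $1\la\sum\|g^j\|_2^3$. This proves the claim.

Now restrict to the ball of radius $\rho$, and apply Lemma \ref{flat} once more, at scale $\max(\rho,K^2)\approx\rho$. The leaf gives mass $\approx\rho^2$ to a $\rho$-slab. This is uniform over the leaves, since the argument applies to any sequence of leaves.

\subsubsection*{Step 5. There are few leaves}
If $\rho\approx R$, then \eqref{claim} is proved. Suppose instead that $\rho\le R^{1-\eps}$. Let $N$ be a fixed positive power of $R$ with $N\le\min(R^\eps,K^{\eps_0})$.

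On the branch to each retained leaf, take the first node with $R^2m_O^{3/2}\le N\rho^2$. It exists by \eqref{leaf}, and it is not the root. Its parent has at most $L$ times its energy, so $R^2m_O^{3/2}\approx N\rho^2$. By \eqref{tree}, there are $\la R^2/(N\rho^2)$ such nodes. One of them therefore has $\ga N$ retained leaves below it.

Choose $\approx N$, but at most $N$, of these leaves, and restrict each to its slab. The resulting measure has mass $\approx N\rho^2$, and $\cA_iEf_{O,i}\ga R^{-2/3}$ on it. The range $KW$ of the averages is $\la\rho^{1/2}$. Split two of the functions $f_{O,i}$ into $\la1$ pieces supported in small discs, and apply Proposition \ref{slab}(b) at a scale $\approx\rho$. We obtain
\[ R^{-2/3}N\rho^2\la\rho^{4/3}N^{5/8}m_O^{1/2}\approx\rho^{4/3}N^{5/8}R^{-2/3}(N\rho^2)^{1/3}. \]
This says $N^{1/24}\la1$, a contradiction. Thus \eqref{claim} holds, and Proposition \ref{inverse} is proved. \qed

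\end{document}
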